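\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=1.2in,vmargin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\TKT}{T_{\rm BKT}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\title[The BKT temperature of the dilute Bose gas]{Microscopic Derivation of the Berezinskii--Kosterlitz--Thouless Temperature for Dilute Two-Dimensional Bose Gases}
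\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A two-dimensional Bose gas does not condense at positive temperature. Classical field theory predicts that it nevertheless has a phase transition, from exponential to algebraic decay of correlations, at a temperature close to $4\pi\rho/\ln|\ln\mathfrak a^2\rho|$. Here $\rho$ is the density and $\mathfrak a$ the scattering length. We prove this for the dilute gas in the thermodynamic limit, with a fixed repulsive potential which may be a hard disc. At any fixed fraction of the predicted temperature, local averages of the one-particle density matrix are bounded below by a power of the distance, with an exponent that vanishes in the dilute limit. Exponential decay above this temperature was proved by Seiringer and Ueltschi. The transition therefore exists, and its temperature is determined to leading order.
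\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The phase coherence of a Bose gas in thermal equilibrium is measured by its one-particle density matrix
\[
\gamma(x,y)=\langle\Psi^*(y)\Psi(x)\rangle ,
\]
where $\Psi$ is the field operator. In two dimensions and at positive temperature there is no Bose--Einstein condensate \cite{Hoh}. The theory of Berezinskii, Kosterlitz and Thouless \cite{Ber,KT} asserts that there are still two phases. The function $\gamma$ should decay exponentially at high temperature and like a power of $|x-y|$ at low temperature.

\medskip
For a dilute gas, the transition can be located by a formal quantum-to-classical limit \cite{Pop,FH}. We use units with $\hbar=2m=k_B=1$. The modes with energy above the chemical potential $\mu$ are almost free, and they carry the density
\[
\int_{p^2>\mu}\frac1{e^{p^2/T}-1}\,\frac{\dd p}{(2\pi)^2}\approx\frac T{4\pi}\ln\frac T\mu ,
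\qquad \mu\sim\frac{\rho}{|\ln\mathfrak a^2\rho|}.
\]
Any further particles form a classical field of nearly constant modulus, whose phase should behave like an XY model at low temperature. This suggests the critical temperature
\begin{equation}\label{TKT}
\TKT(\rho):=\frac{4\pi\rho}{\ln|\ln\mathfrak a^2\rho|}.
\end{equation}

\medskip
Ammari, Farhat, Petrat and Rout \cite{AFPR} showed that the Kubo--Martin--Schwinger (KMS) condition survives the classical limit for one-dimensional Gibbs states. They ask how far the correspondence between quantum and classical equilibrium extends to higher dimensions and to general equilibrium states, such as those of infinite systems. The phase transition above is a basic test of that correspondence. It concerns arbitrarily large distances in a fixed quantum system, so it cannot be read off from a limit theorem in a bounded region. We prove the following statement under Assumption~\ref{ass}.

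\begin{theorem*}
Fix $t<1$ and $\eta>0$. If $\rho$ is small enough and $T=t\,\TKT(\rho)$, then in the thermodynamic limit the averages of $\gamma(0,\cdot)$ over discs of a fixed radius centred at $x$ are at least $c\,(1+|x|)^{-\eta}$. For $t>1$ they decay exponentially.
\end{theorem*}

The first assertion is the new one. The precise statement is Theorem~\ref{main}.

\medskip
\paragraph{\bf Outline of the paper:}
Section~\ref{s:model} describes the gas and its path representation. Section~\ref{s:main} contains the main result, a discussion of earlier work and the strategy. Section~\ref{s:abstract} proves an estimate on random currents in the square lattice, which makes no reference to the gas. Section~\ref{s:proof} deduces the theorem from this estimate and two local propositions, which are proved in Section~\ref{s:local}. Appendix~\ref{s:app} derives the correlation bounds used throughout.

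\section{Two-dimensional Bose gases}\label{s:model}

\subsection{Hamiltonian and Gibbs states}

\begin{assumption}[Interaction potential]\label{ass}
The function $V:\R^2\to[0,\infty]$ is measurable, radial and compactly supported, and it is bounded below by a positive constant near the origin. Its scattering length is denoted by $\mathfrak a$.
\end{assumption}

On the bosonic Fock space over the torus of side $L$, let
\[
H=\bigoplus_{n\ge0}\Big(\sum_{j=1}^n(-\Delta_j-\mu)+\sum_{i<j}V(x_i-x_j)\Big).
\]
Hard cores are interpreted through the Feynman--Kac formula. The interaction energy of $n$ particles is at least $c_Ln^2-C_Ln$, so $Z=\Tr e^{-H/T}$ is finite and all reduced density matrices have bounded kernels. We set
\[
\gamma_L(x,y)=Z^{-1}\Tr\big(\Psi^*(y)\Psi(x)e^{-H/T}\big).
\]

\subsection{Density and chemical potential}

Let $f(T,\rho)$ be the canonical free energy per unit area in the thermodynamic limit. It is convex in $\rho$, and the chemical potentials that correspond to the density $\rho$ are the subgradients $\mu\in\partial_\rho f(T,\rho)$. For the ideal gas, $\partial_\rho f_0=T\ln(1-e^{-4\pi\rho/T})$. We shall use the following result.

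\begin{theorem}[Deuchert--Mayer--Seiringer \cite{DMS}, Mayer--Seiringer \cite{MS}]\label{free}
If $\rho\to0$ and $T/\TKT(\rho)\to t\in(0,\infty)$, then
\[
f(T,\rho)=f_0(T,\rho)+\frac{4\pi\rho^2}{|\ln\mathfrak a^2\rho|}\Big(2-[1-t]_+^2+o(1)\Big).
\]
\end{theorem}

\subsection{Path representation}\label{ss:paths}

Except in the statement of Theorem~\ref{main} and the proof of Lemma~\ref{mu}, we rescale lengths so that $T=1$, and we put $z=e^\mu$. The rescaled potential vanishes for $|x|>a$ and is at least $ca^{-2}$ for $|x|\le ca$, where $a$ is a fixed multiple of the square root of the original temperature. Let $p_s$ be the kernel of $e^{s\Delta}$, let $W^s_{x,y}$ be the bridge measure of mass $p_s(x-y)$, and let $W^s_x=\int\dd y\,W^s_{x,y}$.

We identify Fock space with $L^2$ of the finite subsets of the torus, with the Lebesgue--Poisson measure. Let $A(X,Y)\ge0$ be the kernel of $e^{-H/2}$, so that $Z=\int A^2$. The Feynman--Kac formula \cite{Gin} turns $A^2/Z$ into a probability measure $P$ on \emph{configurations} $\omega$. A configuration consists of
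\begin{itemize}
\item two finite sets $X$ and $Y$;
\item \emph{upper legs}, which are paths on $[0,\frac12]$ matching $X$ to $Y$;
\item \emph{lower legs}, which are paths on $[\frac12,1]$ matching $Y$ to $X$.
\end{itemize}
Each leg has weight $z^{1/2}W^{1/2}$, and the configuration has the further weight $e^{-U}\le1$ due to the interaction. Two legs of the same kind \emph{collide} if their distance is at most $a$ at some time. Only colliding legs contribute to $U$. The legs form loops, and $P$ is the Gibbs measure with energy $U$ for the loop measure $\sum_n n^{-1}z^n\int\dd x\,W^n_{x,x}$. We call $O(\omega)=(X,Y)$ the \emph{shadow} of $\omega$.

The \emph{affinity} of two finite measures is $\Aff(\nu,\nu')=\int\sqrt{\dd\nu\,\dd\nu'}$. It is increasing in each argument and jointly concave, and it does not decrease when both measures are pushed forward by the same map. For a set $Q$, put $A_Q(X,Y)=\int_QA(X\cup\{x\},Y)\,\dd x$. Then
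\begin{equation}\label{overlap}
\int_Q\int_{Q'}\gamma_L=Z^{-1}\int A_QA_{Q'}=\Aff\big(A_Q^2/Z,\;A_{Q'}^2/Z\big).
\end{equation}
The measure $A_Q^2/Z$ describes the shadows of configurations with one additional open path, both of whose ends lie in $Q$.

\section{Main result}\label{s:main}

\subsection{Main statement}

\begin{theorem}[BKT transition of the dilute gas]\label{main}
Let $V$ satisfy Assumption~\ref{ass}, and fix $t>0$ and $\eta>0$ with $t\ne1$. There is $\rho_0>0$ such that the following holds for $\rho<\rho_0$, $T=t\,\TKT(\rho)$ and $\mu\in\partial_\rho f(T,\rho)$.
\begin{enumerate}
\item If $t<1$, there are $c,r_0>0$ such that
\[
\liminf_{L\to\infty}\int_{|y-x|\le r_0}\gamma_L(0,y)\,\dd y\ \ge\ c\,(1+|x|)^{-\eta}\qquad\text{for all }x\in\R^2 .
\]
\item If $t>1$, there are $c,C>0$ such that $\limsup_{L\to\infty}\gamma_L(0,x)\le Ce^{-c|x|}$ for all $x\in\R^2$.
\end{enumerate}
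The constants $c,C,r_0$ may depend on $\rho$.
\end{theorem}

Thus the susceptibility $\int\gamma$ is finite in the second regime and infinite in the first. We do not identify the exponent of the decay, the corrections to \eqref{TKT}, or the behaviour at the transition itself.

\subsection{Background and previous results}

Formula \eqref{TKT} is due to Popov \cite{Pop} and to Fisher and Hohenberg \cite{FH}. The constant inside the outer logarithm was computed numerically in \cite{PRS}. Seiringer and Ueltschi \cite{SU} proved exponential decay above $(1+o(1))\TKT$, and their work is the closest to ours. Part (2) of Theorem~\ref{main} is their result in our boundary conditions. The temperature \eqref{TKT} also appears in the free energy \cite{DMS,MS,HJ}, but these asymptotics do not control correlations at large distances. We know of no earlier proof of algebraic decay for the dilute continuum gas at any positive temperature.

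For classical spin systems the transition was established by Fr\"ohlich and Spencer \cite{FS}; see \cite{vEL} for a more recent proof. Nonlinear Gibbs measures have been derived from Bose gases in bounded or trapped geometries in, among other works, \cite{LNR,FKSS,NZZ,Lia}. In three dimensions, condensation at positive temperature has recently been proved in \cite{OAI}, and an upper bound on the critical temperature is given in \cite{NNSS}. We do not use these results.

Several ingredients have a history. The expression of a correlation as an affinity, and its dual form as a problem of phase estimation, are instances of Uhlmann's theorem \cite{Uhl}. The estimation problem is of the kind studied by Abbe, Massouli\'e, Montanari, Sly and Srivastava \cite{AMMSS}, Garban and Spencer \cite{GSp} and Garban and Sep\'ulveda \cite{GSe}. Our multiscale solution uses Ba{\l}aban's averaging operation \cite{Bal} and G\'acs's principle that isolated errors can be corrected \cite{Gac}.

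\subsection{Proof strategy}

By \eqref{overlap}, we must show that the position of an open path cannot be recognised from the shadow.

We first show that a charge can be moved over a distance $r$, slightly below the healing length, without being noticed. More precisely, the conditional law of the shadow in a box of size $r$ hardly changes if we add the shadows of two independent open paths of opposite charge. On this scale collisions are unlikely, so the question concerns an ideal gas. For an ideal gas that is condensed in the box, it is settled by an overlap computation. The actual gas can be replaced by such a gas because many long paths cross the box, and large loops can be spliced into them without changing the shadow. These long paths exist when $T<\TKT$: a very long loop then gains more from the chemical potential than it loses in collisions.

We then perform such moves on all the edges of a square lattice, in a way that preserves $P$ exactly. This represents the shadow as a function of the divergence of a field of independent random currents, outside a sparse set of edges where a move may fail. It remains to show that such a divergence hides a pair of unit sources, up to a power of their distance. This is the only step that involves arbitrarily large scales, and we begin with it.

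\section{Random currents in an abstract setting}\label{s:abstract}

Orient the edges of $\Z^2$. For a finite set $E$ of edges, let $(k_e)_{e\in E}$ be independent and uniform on $\{-K,\dots,K\}$, and let $\partial k(u)$ be the net current into $u$. Write $\Aff_E(v,v')$ for the affinity between the laws of $\partial k+\delta_v$ and $\partial k+\delta_{v'}$.

\begin{proposition}\label{currents}
For every $\eta>0$ there are $K,W_0,N_0$ and $\delta_0>0$ with the following property. Let $W\ge W_0$ and $v,v'\in\Z^2$. There is a finite box $\Delta$ such that the following holds whenever $\cB=\cB_0\cup\cB_1$ is a random set of edges with
\[
\PP(S\subset\cB_0)\le\delta_0^{|S|},\qquad \PP(\cB_1\text{ meets every square of }S')\le W^{-N_0|S'|}
\]
for all finite sets $S$ of edges and $S'$ of squares of the grid $W\Z^2$. With probability at least $\frac12$,
\[
\Aff_{\Delta\setminus\cB}(v,v')\ge c(W,\eta)\,(1+|v-v'|)^{-\eta}.
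\]
\end{proposition}

\subsection{Dual phases}

Given $\cB$, let $\psi\in\ell^2(\Z^\Delta)$ be the square root of the law of $k$, with $k=0$ on $\cB$. Under $|\hat\psi|^2$ the dual angles $\alpha_e\in[-\pi,\pi]$ are independent and symmetric. They are uniform on $\cB$. Elsewhere they have the Fej\'er distribution, so $\PP(|\alpha_e|>s)\le C/(Ks)$. We use the same recipe to define $\alpha$ on all edges.

Let $d$ be the lattice coboundary. A real function of $d\alpha$ modulo $2\pi$ is called \emph{observable}. We write $\simeq$ for equality up to an observable and a random multiple of $2\pi$. Let $\gamma$ be a lattice path from $v$ to $v'$, and suppose that $\cE\simeq\alpha(\gamma)$ depends only on the angles in $\Delta$. Multiplication by $e^{\ii\cE}$ is a unitary operator which changes $\partial k$ by $\pm(\delta_v-\delta_{v'})$. The Cauchy--Schwarz inequality for each value of $\partial k$ therefore gives
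\begin{equation}\label{dual}
\Aff_{\Delta\setminus\cB}(v,v')\ge\big|\E[e^{\ii\cE}\mid\cB]\big|.
\end{equation}

A random set $\cD$ is \emph{$p$-sparse} if $\PP(S\subset\cD)\le p^{|S|}$ for all finite $S$ whose elements are more than $1000$ apart. For a random 1-form $\varepsilon$, let $\|\varepsilon\|_{\rm G}$ be the least $s$ such that $\E e^{\langle j,\varepsilon\rangle}\le e^{s^2\|j\|_2^2}$ for all finitely supported $j$. By H\"older's inequality this is subadditive.

\begin{lemma}\label{subg}
Suppose that, given $\cB$, the 1-form $\varepsilon$ is symmetric and has range of dependence at most $200$. If $|\varepsilon|\le b+2\pi1_\cD$ and $\cD$ is $p$-sparse, then $\|\varepsilon\|_{\rm G}\le C(b+|\ln p|^{-1/2})$.
\end{lemma}

\begin{proof}
We may assume that $j$ is supported on edges more than $1000$ apart. Conditional independence and symmetry give
\[
\E e^{\langle j,\varepsilon\rangle}=\E\prod_e\cosh(j_e\varepsilon_e)\le\prod_e\cosh(2bj_e)\big(1+p(\cosh4\pi j_e-1)\big),
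\]
and $1+p(\cosh s-1)\le\exp(Cs^2/|\ln p|)$.
\end{proof}

\subsection{One renormalisation step}

Let $[x]\in[-\pi,\pi]$ be a representative of $x$ modulo $2\pi$, chosen so that $[-x]=-[x]$. The input of the step is a large integer $\ell$, a real 1-form $\alpha$, and an observable 2-form $F$ with $F-d\alpha\in2\pi\Z$. A \emph{defect} is a plaquette where $F\ne d\alpha$.

\medskip\noindent\emph{Correction.}
Replace $F(p)$ by $[F(p)]$ wherever $|F(p)|>\ell^{1/10}$. Let $\chi(p)$ equal $1$ for $|p|\le\ell^{1/4}$ and $0$ for $|p|\ge\ell^{1/2}$, and be affine in $\ln|p|$ in between. Then $\|\nabla\chi\|_2^2\le C/\ln\ell$ and $|\nabla\chi|\le C\ell^{-1/4}$. Put $\mathsf T=\chi*F/2\pi$. Consider each plaquette at which $|\mathsf T|$ is maximal within distance $3\sqrt\ell$, with ties broken lexicographically. There, subtract from $F$ the multiple of $2\pi$ nearest to $2\pi\mathsf T$. The result $F'$ is observable.

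Divide $\Z^2$ into blocks of side $\ell$. A block \emph{fails} if, within distance $10\ell$ of it, there are
\begin{enumerate}
\item[(a)] two defects more than $1000$ apart, or
\item[(b)] a plaquette with $|\chi*d\alpha|>0.3$ or $|d\alpha|>\ell^{1/10}$.
\end{enumerate}
Near a block that does not fail, the integer form $q=(F-d\alpha)/2\pi$ is supported within distance $1000$ of one plaquette $p_0$, and $\sum|q|\le C\ell^{1/10}$. If $q_0$ is its total charge, then $|\mathsf T-q_0\chi(\cdot-p_0)|\le0.1$ there. Hence the correction subtracts $2\pi q_0$ at one plaquette within distance $\sqrt\ell$ of $p_0$, and does nothing else.

If the lexicographically first defect of this cluster lies in the block, join all the remaining charges to it by shortest dual paths. Doing this for all blocks that do not fail gives an integer 1-form $m$. Its $\ell^1$ norm is $O(\ell^{3/5})$ per block, and $\tilde\alpha:=\alpha+2\pi m$ satisfies $d\tilde\alpha=F'$ at distance more than $3\ell$ from the failing blocks.

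\medskip\noindent\emph{Averaging.}
The blocks are the sites of a coarse lattice. For a coarse edge in the direction $\mathbf e$, let $Q\alpha$ be the average of $\alpha([x,x+\ell\mathbf e])$ over $x$ in its initial block. Let $S\alpha$ be the single term in which $x$ is the corner of the block. For each $x$ in a block, fix a path in the block from the corner to $x$, in the same way in all blocks. Let $H_0\alpha$ be the average of the sums of $\alpha$ along these paths.

By Stokes' formula there are local linear maps $H_1,Q',S'$ on 2-forms, with $S'$ having integer coefficients, such that
\[
Q=S+dH_0+H_1d,\qquad dQ=Q'd,\qquad dS=S'd,\qquad Q'=S'+dH_1 .
\]
The entries of $Q$ are at most $1/\ell$, and $\|Q\|_{2\to2}\le1$ by Schur's test. A composition of such averagings is again of the same form. The output of the step is
\[
F_+=Q'F',\qquad\alpha_+=Q\alpha+\varepsilon_+,\qquad\varepsilon_+=2\pi Qm+[H_1(F'-d\tilde\alpha)].
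\]
Then
\begin{equation}\label{homot}
\alpha_+\equiv S\tilde\alpha+dH_0\tilde\alpha+H_1F'\pmod{2\pi},
\end{equation}
and consequently $F_+-d\alpha_+\in2\pi\Z$.

Let $\cD_+$ be the part of the coarse lattice within distance $4$ of a failing block. It contains all coarse defects, and $|\varepsilon_+|\le C\ell^{-2/5}+\pi1_{\cD_+}$. The step is odd under $(\alpha,F)\mapsto(-\alpha,-F)$, and its output at a block depends only on the input within distance $20\ell$.

\subsection{Proof of Proposition~\ref{currents}}

\emph{Step 1: Iteration.}
Take $\ell_0$ large, $\ell_{n+1}=\lceil\ell_n^{3/2}\rceil$ and $L_n=\ell_0\cdots\ell_{n-1}$. Iterate the step, starting from $(\alpha,[d\alpha])$ and using $\ell_n$ at level $n$. The data at a site of level $n$ depend on the angles within distance $50L_n$.

The set $\cB_1$ is brought in at the first level $n_1$ with $L_{n_1}\ge W$. Let $\alpha^\circ$ be obtained from $\alpha$ by giving the edges of $\cB_1\setminus\cB_0$ new independent Fej\'er angles. For $n<n_1$, let $(\alpha_n,F_n)$ denote the iterates of $\alpha^\circ$. At level $n_1$ we take $F_{n_1}$ from the iteration of $\alpha$. We also add to $\alpha_{n_1}$ and to $\varepsilon_{n_1}$ the representative $[\,\cdot\,]$ of the difference between the two iterated 1-forms. In this step, the blocks within coarse distance $100$ of $\cB_1$ count as failing. We then continue as before. With $\varepsilon_0=\alpha^\circ$ and $Q_{i,n}$ the averaging from level $i$ to level $n$,
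\[
\alpha_n=\sum_{i\le n}Q_{i,n}\varepsilon_i .
\]
Let $\cD_0$ consist of the edges with $|\varepsilon_0|>1/\ell_0$ and the plaquettes adjacent to them.

We claim that $\cD_n$ is $\ell_n^{-100}$-sparse and that $\|\alpha_n\|_{\rm G}\le\sigma:=C(\ln\ell_0)^{-1/2}$. For $n=0$ the sparseness holds if $K$ is large and $\delta_0$ small. The bound on $\alpha_n$ follows from Lemma~\ref{subg} and the sparseness of $\cD_0,\dots,\cD_n$, because $\sum_i(\ln\ell_i)^{-1/2}\le C(\ln\ell_0)^{-1/2}$.

Suppose that $\cD_{n+1}$ contains $s$ given elements which are more than $1000$ apart. Then (a) occurs near $0.9s$ of them, or (b) occurs near $0.05s$ of them, or $n+1=n_1$ and $\cB_1$ is near $0.05s$ of them. The first two possibilities have probability at most
\[
2^s\big(C\ell_n^4\ell_n^{-200}\big)^{0.9s}\qquad\text{and}\qquad(C\ell_n^2)^s\exp\big(-cs\,\sigma^{-2}\ln\ell_n\big).
\]
The second bound is Chernoff's inequality for the signed sum of the quantities in (b). The third possibility has probability at most $(CW^6)^sW^{-0.05N_0s}$, since $L_{n_1}\le W^3$. For large $\ell_0$ and $N_0$ the sum is at most $\ell_{n+1}^{-100s}$, which proves the claim.

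\medskip\noindent\emph{Step 2: Choice of $\cE$.}
Let $N$ be the first level with $L_N\ge\max(W,|v-v'|)$, and let $v_n,v_n'$ be the sites of level $n$ containing $v,v'$. We work on the event that $\cB_1$ is at distance more than $CL_{n_1}$ from $v$ and $v'$. There the two iterations agree near these points. Modulo $\simeq$, the sum of the iterate of $\alpha$ along a path $\gamma_n$ from $v_n$ to $v_n'$ does not depend on the path.

By \eqref{homot}, the difference between these sums at levels $n$ and $n+1$ is $\simeq\langle j,\tilde\alpha_n\rangle$. Here $j$ is a unit flow from $v_n$ to the uniform measure on its block, minus the analogous flow for $v_n'$. There is a flow $j_n$ in the same blocks, with the same divergence, such that
\[
|j_n(e)|\le C\big(1+\operatorname{dist}(e,\{v_n,v_n'\})\big)^{-1}.
\]
It is obtained by passing through the uniform measures on dyadic squares. As $j-j_n$ is a sum of plaquette boundaries and $F'$ is observable, $\langle j,\tilde\alpha_n\rangle\simeq\langle j_n,\alpha_n\rangle+\mathsf r_n$. The remainder $\mathsf r_n$ vanishes unless there is a defect or a failing block within distance $C\ell_n$ of $v_n$ or $v_n'$. Let $j_N$ be a path of at most two edges from $v_N$ to $v_N'$. We obtain
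\[
\alpha(\gamma)\simeq\cE:=\sum_{i\le N}\langle J_i,\varepsilon_i\rangle+\sum_{n<N}\mathsf r_n,\qquad J_i=\sum_{n=i}^NQ_{i,n}^*j_n .
\]
Since the $L_n$ grow at least geometrically, $J_i$ obeys the same pointwise bound as $j_i$. This construction involves finitely many angles, and it fixes $\Delta$.

For $i\ge1$, move into $\mathsf r_{i-1}$ the terms of $\langle J_i,\varepsilon_i\rangle$ which lie within $200$ lattice spacings of $v_i$ or $v_i'$. The description of $\mathsf r_n$ is unchanged. Group the other terms according to their distance from $\{v,v'\}$ in the original lattice: $\cE_k$ collects the distances in $[8^k,8^{k+1})$, and $\cE_0$ also those below $1$. Given $\cB$, the variable $\cE_k$ depends only on the angles at distances between $8^k/2$ and $2\cdot8^{k+1}$, with no lower limit if $k=0$. The variable $\mathsf r_n$ depends only on those at distance at most $CL_{n+1}\le\ell_n^4$.

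\medskip\noindent\emph{Step 3: Conditional bounds.}
Fix a small $\delta>0$. We show that, for large $\ell_0$, with probability at least $\frac34$,
\begin{equation}\label{quenched}
\E[|\cE_k|\mid\cB]\le\delta,\qquad\PP(\mathsf r_n\ne0\mid\cB)\le\ell_n^{-80}\qquad\text{for all }k,n.
\end{equation}
The second bound follows from Markov's inequality and $\PP(\mathsf r_n\ne0)\le C\ell_n^{-98}$.

For the first, consider the $N_{ik}$ edges of level $i$ within distance $8^{k+1}$ of $\{v,v'\}$. Let $\phi_{ik}$ be the fraction of them in $\cD_i$, and put $\lambda_i=c\ln\ell_i$. Sparseness gives $\E e^{\lambda_iN_{ik}\phi_{ik}}\le2^{N_{ik}}$, and by Jensen's inequality the same holds for $\E[\phi_{ik}|\cB]$. A union bound shows that, with probability close to one, $\E[\phi_{ik}|\cB]\le\lambda_i^{-1/2}$ for all relevant $i,k$. Given $\cB$, each $\varepsilon_i$ is centred and has finite range, and $J_i^2\le C/N_{ik}$ on the edges that enter $\cE_k$. Hence $\E[\cE_k^2|\cB]^{1/2}\le C\sum_i\lambda_i^{-1/4}\le\delta$.

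\medskip\noindent\emph{Step 4: The product over scales.}
Fix $\cB$ satisfying \eqref{quenched}. Let $\Pi_k$ be the product of $e^{\ii\cE_j}$ for $j\le k$ and of $e^{\ii\mathsf r_n}$ for $CL_{n+1}\le8^{k+1}$, with $\Pi_{-1}=\Pi_{-2}=1$. Put $Y_k=e^{\ii\cE_k}-1$. Then $\Pi_k=\Pi_{k-1}+\Pi_{k-1}Y_k+R_k$, with $\E|R_k|\le\delta8^{-k}$. Iterating this identity gives
\[
\Pi_k-\Pi_{k-1}=\sum_{j\le k}\big(\Pi_{j-2}Y_j\cdots Y_k+R_jY_{j+1}\cdots Y_k\big).
\]
The variables $\Pi_{j-2}$ and $R_{j-2}$ are independent of $Y_j,Y_{j+1},\dots$, and every second $Y_j$ forms an independent family. Thus $\E|Y_j\cdots Y_k|\le(2\delta)^{(k-j+1)/2}$. With $\varphi_k=\E\Pi_k$,
\[
|\varphi_k-\varphi_{k-1}|\le\sum_{j\le k}\Big((2\delta)^{(k-j+1)/2}|\varphi_{j-2}|+2\delta\,8^{-j}(2\delta)^{(k-j-1)_+/2}\Big).
\]
If $|\varphi_j|\ge|\varphi_{j-1}|/2$ for all $j<k$, the right side is at most $C\sqrt\delta\,|\varphi_{k-1}|$. By induction, $|\varphi_k|\ge(1-C\sqrt\delta)^{k+1}$.

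The product is complete when $8^k\ge CL_N$, and $L_N\le C\max(W,|v-v'|)^{5/2}$. Choosing $\delta$ small in terms of $\eta$ and using \eqref{dual} proves the proposition. \qed

\section{Derivation of the algebraic lower bound}\label{s:proof}

\subsection{Scales}

Put
\[
g=\frac{8\pi}{\ln a^{-2}},\qquad\kappa=\frac1{4\pi}\ln\frac1g .
\]
The dilute limit is $g\to0$, and $o(1)$ refers to this limit. The torus is always taken large after all other parameters have been fixed.

\begin{lemma}\label{mu}
In the units of Section~\ref{ss:paths}, $\mu=(1+t^{-1}+o(1))\,g\kappa$ if $t<1$. If $t>1$, then $\mu<0$ for small $\rho$.
\end{lemma}

\begin{proof}
We work in the original units and put $\mathsf l=|\ln\mathfrak a^2\rho|$. Apply Theorem~\ref{free} at the same $T$ and at the density $x\rho$, with $x$ fixed and close to $1$. The interaction term is $4\pi\rho^2\mathsf l^{-1}(2x^2-[x-t]_+^2+o(1))$, while $\partial_\rho f_0=-(1+o(1))T\mathsf l^{-x/t}$.

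For $t<1$ the ideal part is negligible. Convexity, followed by $x\to1$, gives $\mu=8\pi\rho\,\mathsf l^{-1}(1+t+o(1))$. It remains to note that $8\pi/\mathsf l=(1+o(1))g$ and $\rho/T=(1+o(1))\kappa/t$. For $t>1$ the ideal part dominates, so $f(T,x\rho)<f(T,\rho)$ for some $x>1$.
\end{proof}

If $\mu<0$, then $\gamma_L\le\sum_{n\ge1}z^np_n$ by Ginibre's domination \cite{Gin}. This proves Theorem~\ref{main}(2). From now on $t<1$, so that
\begin{equation}\label{gain}
\mu\le Cg\kappa,\qquad\mu-2g\kappa\ge c\mu .
\end{equation}
We set
\[
\xi=\mu^{-1/2},\qquad r=\xi/\kappa^2,\qquad M=(\ln\kappa)^{2/3},\qquad R=100M\xi .
\]
Note that $g\kappa\xi^2\asymp1$, $g\kappa^3r^2\to0$ and $\ln\xi^2=(4\pi+o(1))\kappa$.

The edges of $r\Z^2$ are called \emph{links}, and $\Lambda_e(s)$ is the square of side $s$ centred at the link $e$. A family of events $(\mathcal H_e)$ is \emph{rare} if
\[
\PP\Big(\bigcap_{e\in S}\mathcal H_e\Big)\le\varpi^{|S|}
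\]
for all sets $S$ of links at mutual distance at least $R$, where $\varpi=O(\kappa^{-N})$ for every $N$. A finite union of rare families is rare.

\subsection{Uniform estimates for the Gibbs states}

Let $G(x)=\sum_{n\ge1}n^{-1}e^{-\mu n-c|x|^2/n}$, periodised. Then $G\le C\kappa$ and $G(x)\le C(1+\ln_+(\xi/|x|))e^{-c|x|/\xi}$. The next result is proved in Appendix~\ref{s:app}.

\begin{proposition}[Correlation bounds]\label{corr}
\leavevmode
\begin{enumerate}
\item The correlation functions of $X$ are at most $\prod_{j}C\big(\kappa+\sum_iG(x_i-x_j)\big)$.
\item Suppose that each square of the grid $\xi\Z^2$ contains at most two of the points $x_j$. Consider disjoint parts $\sigma_j$ of loops, starting from $x_j\in X$ and with durations $s_j\in\frac12+\mathbb N_0$, $s_j\le\xi^2$. Their correlation measure is at most $\prod_jC\kappa\,\dd x_j\,W^{s_j}_{x_j}(\dd\sigma_j)$.
\end{enumerate}
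\end{proposition}

The probability of hitting a given leg depends on its roughness. Divide the time interval of a leg $\sigma$ into equal intervals $J$ of length about $g^{30}$, and these into equal intervals $I$ of length $h\approx g^{100}$. Let $c_I(\sigma)$ be the integral over $x$ of the probability that a Brownian path, started at $x$ at the beginning of $I$, collides with $\sigma$ during $I$.

If $\sigma$ is Brownian, the $c_I$ are independent and identically distributed. Their mean $\bar c$ is the expected area of a Wiener sausage for the generator $2\Delta$. By \cite{Spi}, this is $(8\pi+o(1))h/\ln(h/a^2)=(1+o(1))gh$.

A leg is \emph{regular} if its diameter is at most $\kappa$ and, on each $J$, its oscillation is at most $g^{11}$ and $\sum_{I\subset J}(c_I-\bar c)\le g^2|J|$. This notion is invariant under translations and time reversal.

\begin{lemma}\label{regular}
A Brownian leg is regular except with probability $g^{30}$. If $\sigma$ is regular, then
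\begin{align}
\int\dd x\,W_x^{1/2}(\text{collision with }\sigma)&\le\big(\tfrac12+o(1)\big)g,\label{hit1}\\
W_x^{1/2}(\text{collision with }\sigma)&\le Cg\kappa\qquad\text{if }|x-\sigma(0)|\ge g^{10}.\label{hit2}
\end{align}
\end{lemma}

\begin{proof}
We have $c_I\le C(h+\operatorname{osc}_I(\sigma)^2)$, so $\E c_I^2\le Ch^2$. Chebyshev's inequality and Gaussian tail bounds give the first assertion. For \eqref{hit1}, sum over $I$ and use the invariance of Lebesgue measure. For \eqref{hit2}, a collision during the first $J$ has probability $O(e^{-c/g})$. At a later time $s$ the density of the path is at most $1/(4\pi s)$, and the sum over $I$ is at most $Cg\ln g^{-30}$.
\end{proof}

\begin{definition}
A link $e$ is \emph{tame} if the following hold in $\Lambda_e(10M\xi)$. All legs meeting this square are regular. No two points of $X$ are within distance $g^{10}$. Each square of side $r$ contains at most $C_1\kappa r^2$ points of $X$, where $C_1$ is a large constant.
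\end{definition}

\begin{lemma}\label{tame}
The events that $e$ is not tame are rare.
\end{lemma}

\begin{proof}
By Proposition~\ref{corr}(1), close pairs are rare with $\varpi=C\kappa^2R^2g^{20}$.

Next fix one square of the grid $r\Z^2$ near each $e\in S$, and let $k=\lceil\ln^2\kappa\rceil$. Consider the joint factorial moment of order $k$ in each square. The terms $G(x_i-x_j)$ from different squares contribute $O(1)$ to each factor. Within one square, the arithmetic--geometric mean inequality and Minkowski's inequality bound the average of the product by $(C\kappa+Ck(k+\ln\kappa))^k$. The moment is thus at most $(C\kappa r^2)^{k|S|}$. Markov's inequality and a union bound over the squares give $\varpi=C(R/r)^22^{-k}$.

For irregular legs it suffices, by time reversal, to treat upper ones. In each square of the grid $\xi\Z^2$, select the irregular upper leg $\sigma$ of largest diameter that starts there. Let $n(\sigma)$ be the number of $e\in S$ for which $\Lambda_e(10M\xi)$ is within distance $\operatorname{diam}\sigma$ of that square. Then $n\le1$ if $\operatorname{diam}\sigma\le\xi$, and $n\le C(\operatorname{diam}\sigma/\xi)^2$ otherwise. By Proposition~\ref{corr}(2), the probability that $\sum n(\sigma)\ge|S|$ is at most
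\[
g^{|S|}\prod_{\text{squares}}\Big(1+C\kappa\xi^2\,\E\big[(g^{-n(\sigma)}-1)1_{\sigma\text{ irregular}}\big]\Big)\le(2g)^{|S|},
\]
where $\sigma$ is a Brownian leg. We used Lemma~\ref{regular}, the Gaussian tail of the diameter, and $\kappa/\xi^2\to0$.
\end{proof}

\subsection{Local moves}

Let $Q_v$ be the square of side $r$ centred at $v\in r\Z^2$. A \emph{segment} at $v$ is a random path whose law is the normalised restriction of
\[
\sum_{r^2\le n\le2r^2}\int\dd x\,W_x^n
\]
to the paths contained in $Q_v$. It has \emph{type $0$} if we let it start at time $0$, and \emph{type $\frac12$} if we let it start at time $\frac12$. Its shadow consists of the points where two of its legs meet. A segment of type $0$ has one more $Y$-point than $X$-points, and a segment of type $\frac12$ has one fewer.

Put $B_e=\Lambda_e(14r)$. The \emph{exterior} of $e$ is the family of legs not contained in $B_e$. Given the exterior, the law of the remaining legs depends only on the exterior legs that come within distance $a$ of $B_e$.

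Let $e$ go from $v$ to $v'$, and let $|j|\le K$. Let $\Xi_j$ be the union of the shadows of independent segments: $K-j$ of type $0$ at $v$, $K+j$ of type $0$ at $v'$, and $2K$ of type $\frac12$ at $v$. Define $\vartheta_e$ as the maximum over $j$ of the total variation distance between the laws of $O(\omega)$ and $O(\omega)\cup\Xi_j$, given the exterior.

To estimate $\vartheta_e$ we \emph{mark} each point of $X$ independently with probability $r^{-2}$. A \emph{piece} is the part of a loop between two consecutive marks. Let $E_1,E_2$ be the squares of side $r$ centred at distance $4r$ to the left and to the right of the centre of $e$. A piece is \emph{useful} for $e$ if it goes from $E_1$ to $E_2$, its $X$- and $Y$-points lie in $\Lambda_e(12r)$, and its legs lie in $B_e$. Given an integer $n_0$, the link $e$ is \emph{poor} if it is not tame or has fewer than $n_0$ useful pieces.

\begin{proposition}[Abundance of long paths]\label{abundance}
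For every fixed $n_0$, the events that $e$ is poor are rare.
\end{proposition}

\begin{proposition}[Transport of charge]\label{transport}
For all $K$ and $\delta>0$ there is $n_0$ such that, for small $g$,
\[
\vartheta_e\le\delta+\PP(e\text{ is poor}\mid\text{exterior of }e).
\]
\end{proposition}

Both propositions are proved in Section~\ref{s:local}.

\subsection{Proof of the main Theorem~\ref{main}}

Take $K,\delta_0,N_0$ from Proposition~\ref{currents}. Choose $\delta$ small in terms of these, then $n_0$, and then $g$ small. Fix $v,v'\in r\Z^2$, identify $r\Z^2$ with $\Z^2$, and let $\Delta$ be the box that corresponds to $W=\lceil R/r\rceil$.

\medskip\noindent\emph{Step 1: A procedure that preserves $P$.}
By maximal coupling, there is a measurable map with the following properties. Its input is $\omega$, $j$, $\Xi_j$ and an independent uniform variable. Its output $\omega'$ has the same exterior of $e$ as $\omega$, and the same conditional law. Moreover $O(\omega')=O(\omega)\cup\Xi_j$, except with conditional probability at most $\vartheta_e$. In the exceptional case we say that the move \emph{fails}. The map can be chosen to use only the legs within distance $a$ of $B_e$.

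Colour the links with a bounded number of colours, so that the squares $B_e$ of one colour are at distance at least $r$ from one another. Let $\mathcal Z$ denote the following independent data: a configuration with law $P$, a uniform variable for each link, and at each vertex a list of independent segments of each type.

Given $k\in\{-K,\dots,K\}^\Delta$, perform the moves with $j=k_e$, one colour after another. Each move takes the next unused segments from the lists. For every fixed $k$, all intermediate configurations and the final one $\omega^k$ have law $P$. There is an absolute constant $D$ such that the outcome of the move at $e$, and the segments it takes, depend on $k$ only within distance $D$ of $e$.

\medskip\noindent\emph{Step 2: The set of failures.}
Let $\cB_1'$ be the set of links where $\vartheta_e>2\delta$ at the time of the move, for some $k$. Let $\cB_0'$ be the set of the other links where the move fails for some $k$. Let $\cB_0$ and $\cB_1$ be their $D$-neighbourhoods. These sets are functions of $\mathcal Z$.

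Fix $k$ and a set $S$ of links of one colour. Given the legs outside their squares, the moves at these links are independent. Hence the probability that they all fail while $\vartheta_e\le2\delta$ is at most $(2\delta)^{|S|}$. If the links are at mutual distance at least $R$, conditional independence and Propositions~\ref{transport} and~\ref{abundance} also give
\[
\PP(\vartheta_e>2\delta\text{ for all }e\in S)\le\delta^{-|S|}\,\PP(\text{all }e\in S\text{ are poor})\le(\varpi/\delta)^{|S|}.
\]
Only $C_K^{|S|}$ choices of $k$ are relevant to $S$. Every set of links, or of $W$-squares, has a well separated subset of proportional size, and $W\le\kappa^3$. A union bound therefore shows that $\cB=\cB_0\cup\cB_1$ satisfies the hypotheses of Proposition~\ref{currents}.

\medskip\noindent\emph{Step 3: The shadow depends only on the divergence.}
Now let $k$ be uniform and independent of $\mathcal Z$. Condition on $\mathcal Z$ and on $k|_\cB$. The currents on $\Delta\setminus\cB$ are still independent and uniform. At a link of $\cB_0'\cup\cB_1'$, both the change of the shadow and the segments taken are now fixed. Every other move adds exactly the shadows of its segments.

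At a vertex $u$, the number of segments taken is $K\deg u+\partial k(u)$ for type $0$, and does not depend on $k$ for type $\frac12$. Let $\sigma_u^k$ be the first unused segment of type $0$ at $u$. It follows that there is a map $\Phi$, depending only on the conditioning, such that
\begin{equation}\label{Phi}
O(\omega^k)\cup O(\sigma_u^k)=\Phi(\partial k+\delta_u)\qquad\text{for }u\in\{v,v'\}.
\end{equation}

\medskip\noindent\emph{Step 4: Conclusion.}
For fixed $k$, the segment $\sigma_u^k$ is independent of $\omega^k$. By Proposition~\ref{corr}(2) and Lemma~\ref{regular}, it collides with $\omega^k$ or with itself with probability at most $Cg\kappa r^2+o(1)=o(1)$. This event depends on boundedly many coordinates of $k$. Hence, with probability $1-o(1)$, the data $\mathcal Z$ are such that there is no such collision for any $k$ or any $u\in\{v,v'\}$. Call this event $\mathcal G$.

By the description of $A_Q^2$ in Section~\ref{ss:paths}, there is $c(r)>0$ such that
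\[
A_{Q_u}^2/Z\ \ge\ c(r)\,\PP\big(\mathcal G,\ O(\omega^k)\cup O(\sigma_u^k)\in\cdot\,\big).
\]
We combine \eqref{overlap}, \eqref{Phi}, the properties of the affinity and Proposition~\ref{currents} to get
\[
\int_{Q_v}\int_{Q_{v'}}\gamma_L\ \ge\ c(r)\,\E\big[1_{\mathcal G}\Aff_{\Delta\setminus\cB}(v,v')\big]\ \ge\ c\,(1+|v-v'|)^{-\eta}
\]
for all large $L$. Since $\gamma_L$ is nonnegative and translation invariant, this proves Theorem~\ref{main}(1), with $r_0=3r$ in the rescaled units. \qed

\section{Local analysis}\label{s:local}

\subsection{Collisions of bridges}

Call a Brownian bridge \emph{admissible} if its duration is an integer $n\le\xi^2$ and its end points are at distance at most $n/\kappa$. We say that it is \emph{separated} from a family of legs if two conditions hold. Its starting point is at distance at least $g^{10}$ from the starting points of their upper legs. The same holds for its end point and the end points of their lower legs.

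\begin{lemma}\label{bridges}
Let $\mathcal T$ be a family of regular legs, at most $C\kappa r^2$ of which meet any square of side $r$. An admissible bridge separated from $\mathcal T$ collides with $\mathcal T$ or with itself with probability at most $Cg\kappa n+o(1)$. Two independent admissible bridges, whose starting points and whose end points are at least $g^{10}$ apart, collide with probability at most $Cg\xi^2$.
\end{lemma}

\begin{proof}
We may discard the event that a bridge has an irregular leg, whose probability is $O(g^{20})$. Consider the leg at time $j$, other than the first or the last. On regular legs, its law is at most $C\,D_j(x)\,\dd x\,W_x^{1/2}$, where $D_j$ is a Gaussian density with variance of order $\min(j,n-j)$. This follows from the explicit bridge density, because $\kappa$ times the slope of the bridge is bounded.

Put $D=\sum_jD_j$. Summing over the squares $Q$ of side $r$,
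\[
\sum_Qr^2\sup_QD\le C(n+\kappa r^2),\qquad\|D\|_2^2\le Cn .
\]
By \eqref{hit1}, the expected number of collisions with $\mathcal T$ is at most $Cg\kappa(n+\kappa r^2)$. The first and last legs add $Cg\kappa\cdot\kappa r^2=o(1)$ by \eqref{hit2}.

Two legs at time distance $j$ collide with probability at most $Cg(j^{-1}+(n-j)^{-1})$. Summing over the pairs gives $Cg\,n\ln n\le Cg\kappa n$. For two bridges, \eqref{hit1} and the bound on $\|D\|_2$ give $Cg\xi^2$. The legs within time $\kappa^2$ of the ends, for which $D_j$ varies on the scale of a leg, contribute only $g\kappa^{O(1)}$.
\end{proof}

\subsection{Abundance of long paths}

Fix a large constant $K_1$ and put $\Lambda_e'=\Lambda_e(2K_1\xi)$. Let $\tau=\lfloor c_0\xi^2\rfloor$, with $c_0$ so small that $Cg\kappa\tau\le\frac1{10}$ in Lemma~\ref{bridges}. A loop is \emph{long} if its duration exceeds $\tau$. The next lemma is where the value of $\TKT$ enters.

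\begin{lemma}\label{long}
Let $\mathcal L_e$ be the event that the long loops have at most $\sqrt\kappa\,\xi^2$ points of $X$ in $\Lambda_e'$, and that all their legs meeting $\Lambda_e'$ are regular. These events are rare.
\end{lemma}

\begin{proof}
On $\mathcal L_e$ we insert a very long loop and bound its weight from below. Let $s$ be an integer between $\xi^2/\ln^3\kappa$ and $2\xi^2/\ln^3\kappa$, and let $n$ be an even integer close to $\ln^5\kappa$.

\medskip\noindent\emph{Self-interaction.}
Let $\hat p(x-y)$ be the $W^s_{x,y}$-measure of the paths of diameter at most $\xi$ that have regular legs and do not collide with themselves. This kernel is symmetric. Two legs of the same kind at time distance $j$ are joined by a free path of duration $j-\frac12$. Hence \eqref{hit1} gives
\[
\int(p_s-\hat p)\le(1+o(1))\,gs\sum_{j\le s}p_{j-1/2}(0)+O\big(sg^{30}+e^{-c\ln^3\kappa}\big)=(1+o(1))\,g\kappa s .
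\]
Let $\lambda$ be the norm of $\hat p$ restricted to $\Lambda_e(K_1\xi)$. Testing with the Dirichlet ground state of this square, we find
\[
\lambda\ge\exp\big(-(1+o(1))\,s\,(g\kappa+2\pi^2\mu/K_1^2)\big)\ge\tfrac12 .
\]
The rooted loops made of $n$ such paths, joined at points of this square, have total Wiener measure $\Tr\hat p^{\,n}\ge\lambda^n$.

We remove the loops in which two of the $n$ paths collide. Fix two legs in different paths and drop all other constraints on these two paths. A connecting part of duration $j$ containing $i$ complete paths has kernel at most $C\lambda^i/\min(j,s)$. To see this, bound its first and last complete paths by $p_s$ and the others in operator norm. By \eqref{hit1}, the integral over the two colliding legs is at most $Cg\xi^2$. The sum over all pairs is at most $Cn^2g\xi^2\lambda^n=o(\lambda^n)$.

In the same way, on $\mathcal L_e$, the loops that collide with an existing long loop have measure at most $Cng\sqrt\kappa\,\xi^2\lambda^n=o(\lambda^n)$. A set of loops of measure at least $\lambda^n/2$ remains.

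\medskip\noindent\emph{Short loops.}
Given the long loops, the short ones form a point process whose conditional intensity is at most the loop measure, because $V\ge0$. It is therefore stochastically dominated by the Poisson process with this intensity \cite{GK}. In that process, the intensity of legs of each kind is at most
\[
\sum_{j\le\tau}z^jp_{j-1/2}(0)\,\dd x\,W_x^{1/2}=(1+o(1))\,\kappa\,\dd x\,W_x^{1/2}.
\]
By \eqref{hit1}, the short loops avoid a given family of $2ns$ regular legs with probability at least $e^{-(1+o(1))g\kappa ns}$. This bound is multiplicative over several such families.

\medskip\noindent\emph{Insertion.}
We sum over $s$. By \eqref{gain}, for $K_1$ large, the weight of the insertion is at least
\[
w:=\sum_s\frac{z^{ns}}{ns}\,\frac{\lambda^n}2\,e^{-(1+o(1))g\kappa ns}\ge e^{c\ln^2\kappa}.
\]
Insert one loop for each $e\in S$. Each has at least $\xi^2$ points of $X$, all in $\Lambda_e'$. Thus a resulting configuration arises in at most $(2\sqrt\kappa)^{|S|}$ ways. It follows that $w^{|S|}P(\bigcap_{e\in S}\mathcal L_e)\le(2\sqrt\kappa)^{|S|}$.
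\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{abundance}]
For a point $x\in X$ on a long loop, its \emph{stretch} is the part of the loop of duration $\tau$ that starts at $x$. Call $x$ \emph{slow} if its stretch stays within distance $M\xi$ of $x$.

For a point $x\in\Lambda_e'$ that is not slow, stop the loop at the first $Y$-point after it has left this disc. If the links are tame, these stopped paths are disjoint for different $e\in S$. By Proposition~\ref{corr}(2), the expected product of the numbers of such points, on the event that the links are tame, is at most $(C\kappa\xi^2e^{-cM^2})^{|S|}$. Together with Lemmas~\ref{tame} and~\ref{long}, this shows that, outside a rare family, $e$ is tame and $\Lambda_e'$ contains at least $\sqrt\kappa\,\xi^2/2$ slow points.

Now \emph{tag} each point of $X$ independently with probability $\kappa^{-1/4}/\tau$. A tagged point $x\in\Lambda_e'$ on a long loop is \emph{active} if its stretch has no other tag, ends within distance $M\xi$ of $x$, and stays within distance $3M\xi$ of $x$. Active stretches are disjoint.

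Cut the loops into arcs of duration between $\tau$ and $2\tau$. Given $\omega$, the events that an arc contains a slow active point have bounded range of dependence, and their probabilities add up to at least $c\kappa^{1/4}$. By Chernoff's bound there are at least $m=\lceil\kappa^{1/5}\rceil$ active points, again outside a rare family.

Condition on everything except the interiors of the first $m$ active stretches, in a fixed order of their starting points, and the marks on these interiors. Do this simultaneously for all $e\in S$; different links are then independent. Resampling these stretches does not change the active set. We may assume that the frozen data satisfy the conditions of tameness.

The conditional law is that of $m$ independent admissible bridges $\sigma_i$ with weight $\phi\prod_i\phi_i(\sigma_i)$. Here $\phi_i$ contains the confinement, the self-interaction and the interaction with the frozen legs, and $\phi$ is the mutual interaction. By Lemma~\ref{bridges}, $\E\phi_i\ge\frac12$. Under the product of the laws weighted by $\phi_i$, we have $\E\phi\ge1-Cm^2g\xi^2\ge\frac12$. So the conditional law is at most twice this product.

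For one free bridge, let $\mathsf N$ count the useful pieces that start at a time in $[\tau/M,2\tau/M]$ and have duration in $[r^2,2r^2]$. At those times the mean of the bridge is within $C\xi$ of $E_1$, and its variance is of order $\tau/M$. Its density on $E_1$ is thus between $e^{-CM}/\tau$ and $CM/\tau$. A mark in $E_1$ starts such a piece with probability at least $c$. Therefore $\E\mathsf N\ge e^{-CM}$. Bounding $\mathsf N$ by the number of marks in $E_1$ at those times gives $\E\mathsf N^2\le C\ln^2\kappa$.

Under the $\mathsf N$-biased law, the path consists of three admissible bridges. The middle one is conditioned on an event of probability at least $c$, and the two junctions have densities $O(r^{-2})$. Lemma~\ref{bridges} gives $\E[\mathsf N1_{\phi_i=1}]\ge\frac12\E\mathsf N$. By the Cauchy--Schwarz inequality, each weighted bridge contains a useful piece with probability at least $e^{-CM}=\kappa^{-o(1)}$. The probability that fewer than $n_0$ of the $m$ bridges do so is $O(\exp(-\kappa^{1/6}))$.
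\end{proof}

\subsection{Charges in a condensed ideal gas}

Let $B=\Lambda_e(4r)$, and let $\mathsf k_B$ be the Dirichlet heat kernel of $B$ at time $\frac12$. Its eigenvalues are $e^{-\lambda_j/2}$, $j\ge0$, with $\lambda_0\asymp r^{-2}$ and $\lambda_j-\lambda_0\ge cj/r^2$. Its normalised ground state $\varphi$ is of order $1/r$ on the squares $Q_v$ at both ends of $e$.

For a nonnegative symmetric kernel $\mathsf k$ of norm less than one, let $P_{\mathsf k}$ be the probability measure proportional to $(\operatorname{per}\mathsf k(X,Y))^2$. It is the law of the shadow of an ideal gas whose legs have weight $\mathsf k$.

\begin{lemma}\label{ideal}
Let $\mathsf k=e^{(\lambda_0-\epsilon^3/r^2)/2}\,\mathsf k_B$. Add to a sample of $P_{\mathsf k}$ the shadows of two independent segments, one of each type, located at any ends of $e$. The total variation distance between the resulting law and $P_{\mathsf k}$ tends to zero as $r\to\infty$ and then $\epsilon\to0$.
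\end{lemma}

\begin{proof}
Put
\[
\mathsf k'=e^{(\lambda_0-\epsilon/r^2)/2}\,\mathsf k_B+\theta\,|\varphi\rangle\langle\varphi|,\qquad\theta=e^{-\epsilon^3/2r^2}-e^{-\epsilon/2r^2}.
\]
The kernels $\mathsf k$ and $\mathsf k'$ commute and have the same top eigenvalue. The permanent is the kernel of the second quantisation, and it is nonnegative. With $t_j,t_j'$ the eigenvalues of the two kernels, we therefore have
\[
\Aff(P_{\mathsf k},P_{\mathsf k'})=\prod_{j\ge1}\frac{\sqrt{(1-t_j^2)(1-t_j'^2)}}{1-t_jt_j'}\ge1-C\epsilon^2\sum_{j\ge1}j^{-2}.
\]
It suffices to prove the lemma for $P_{\mathsf k'}$.

Expand each leg of this gas according to the two terms of $\mathsf k'$, and delete the legs of rank one. What remains is an independent family of closed loops, together with open chains of points whose ends have weight $\varphi$. There are four kinds of chains:
\begin{itemize}
\item $i$ chains with both ends in $Y$, and equally many with both ends in $X$;
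\item $j$ chains whose two ends both lack an upper leg;
\item $j'$ chains whose two ends both lack a lower leg.
\end{itemize}
The total weight of a chain is $m=(1-e^{-\epsilon/r^2})^{-1}$ for the first two kinds, and $m'=e^{-\epsilon/2r^2}m$ for the others. The deleted legs can be restored in $(i+j)!\,(i+j')!$ ways. Hence, given $(i,j,j')$, the chains are independent, and the law of $(i,j,j')$ is proportional to
\[
(\theta m)^{2i}(\theta m')^{j+j'}\binom{i+j}i\binom{i+j'}i .
\]
As $r\to\infty$, both $\theta m$ and $\theta m'$ tend to $(1-\epsilon^2)/2$. Summing over $j$ and $j'$ shows that $i$ is geometric, with mean of order $\epsilon^{-2}$. Given $i$, the numbers $j$ and $j'$ are negative binomial. So $\epsilon i\to\infty$ and $j/i,\,j'/i\to1$ in probability.

The shadow of a segment of type $0$ is a chain with both ends in $Y$. Its density is at most $Cr^{-4}\prod\mathsf k_B$. On the same chains, the normalised law of a chain of the first kind has density at least $c\epsilon r^{-4}\prod\mathsf k_B$. The ratio $h$ of the two densities is thus at most $C/\epsilon$. The same holds for type $\frac12$, with a ratio $h'$.

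Adding the two segments multiplies the law of the chains by
\[
\frac{i^2}{(\theta m)^2(i+j)(i+j')}\Big(\frac1i\sum h\Big)\Big(\frac1i\sum h'\Big),
\]
where the sums run over the chains of the first and second kinds. The two averages have conditional mean $1$ and variance at most $C/(\epsilon i)$. The product therefore tends to $1$ in probability.
\end{proof}

\subsection{Splicing loops into long paths}

Put $\zeta=z(1-r^{-2})=e^{-(1+o(1))/r^2}$. A \emph{free piece} is a path between two given points of $E_1$ and $E_2$. Its law is proportional to $\sum_n\zeta^nW^n$, restricted to the paths whose $X$- and $Y$-points lie in $\Lambda_e(12r)$.

By the standard heat kernel bounds in a square, the Green function of these paths is of order one between any two of the sets $E_1$, $E_2$ and $B$. Between points $w,w'$ it is at most
\[
C\,\mathsf g(w-w'),\qquad\mathsf g(w)=1+\ln_+\frac r{1+|w|}.
\]
The contribution of the durations above $\epsilon'r^2$ is at most $C(\epsilon')$.

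\begin{lemma}\label{splice}
Let $\sigma$ be a random rooted loop in $B$ whose law is at most
\[
C_2\,r^{-2}\sum_{\epsilon'r^2\le n\le r^2/\epsilon'}\zeta^n\int\dd x\,W^n_{x,x}.
\]
Adding its shadow to that of $n_0$ independent free pieces changes the law of the latter by at most $C(C_2,\epsilon')/\sqrt{n_0}$ in total variation.
\end{lemma}

\begin{proof}
We record only the ordered $X$- and $Y$-points of the pieces. Given the ends $(x,y)$ of an upper leg, the density of its midpoint is
\[
\mathsf m_w=\frac{p_{1/4}(x-w)\,p_{1/4}(w-y)}{p_{1/2}(x-y)}\le C .
\]
Let $\mathsf L(w)$ be the sum of $\mathsf m_w$ over the upper legs of all the pieces, and let $\bar{\mathsf L}=\E\mathsf L$. For $w,w'\in B$, the Green function bounds and the independence of the pieces give
\[
\bar{\mathsf L}(w)\asymp n_0,\qquad\operatorname{Cov}(\mathsf L(w),\mathsf L(w'))\le Cn_0\,\mathsf g(w-w').
\]

Let $w_1,\dots,w_n$ be the midpoints of the upper legs of $\sigma$. Choose an index $i$ and an upper leg of a piece, with weight $\mathsf m_{w_i}/(n\bar{\mathsf L}(w_i))$. Exchange the $Y$-ends of this leg and of the $i$-th upper leg of $\sigma$. This splices $\sigma$ into the piece, and it does not change the total shadow. The total weight of the choices is
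\[
\mathsf V=\frac1n\sum_i\frac{\mathsf L(w_i)}{\bar{\mathsf L}(w_i)} .
\]
It has mean $1$, and variance at most $Cn_0^{-1}\E\,n^{-2}\sum_{i,i'}\mathsf g(w_i-w_{i'})\le C/n_0$.

The weighted image measure has a density $\mathsf V'$ with respect to the law of the pieces, and $\E\mathsf V'=1$. Indeed, the four kernels $p_{1/4}$ at the common midpoint recombine into the two new legs. This shows that $\mathsf V'$ is a sum of $n_0$ independent terms, one for each piece. Each term is at most $C\mathsf I/n_0$, where
\[
\mathsf I=r^{-2}\sum_{s'-s\ge\epsilon'r^2}\int_B\mathsf m_w(\text{leg }s)\,\mathsf m_w(\text{leg }s')\,\dd w .
\]
To bound $\E\mathsf I^2$, order the four times. If two of them coincide, bound one factor $\mathsf m$ by a constant. Two consecutive visits to the same point are at least $\epsilon'r^2$ apart in time, so they contribute a constant. Each passage between $w$ and $w'$ contributes $C\mathsf g(w-w')$. Hence
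\[
\E\mathsf I^2\le Cr^{-4}\int_B\int_B\mathsf g(w-w')^3\,\dd w\,\dd w'\le C,
\]
and $\operatorname{Var}\mathsf V'\le C/n_0$. The distance to be estimated is at most $\E|\mathsf V-1|+\E|\mathsf V'-1|$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{transport}]
Condition on everything except the unmarked loops contained in $B$ and the interiors of the first $n_0$ useful pieces. This refines the conditioning on the exterior, and total variation is convex. It therefore suffices to bound the conditional distance by $\delta$ when there are $n_0$ useful pieces and the frozen data satisfy the conditions of tameness.

\medskip\noindent\emph{Removal of the interaction.}
Let $P_0$ be the law of $n_0$ independent free pieces and an independent ideal gas in $B$ with fugacity $\zeta$. The conditional law is $P_0$ weighted by $e^{-U}$ and by the indicator that all legs lie in $B_e$.

Each Green function is at most $C\kappa$. So, under $P_0$, the intensity of one leg is at most $C\kappa^2\,\dd x\,W_x^{1/2}$, and that of two legs of the same kind is at most $C\kappa^3$ times the product measure. The first and last legs of the pieces are exceptions. They have one fixed end, separated from the other fixed points, and density at most $C\kappa$ with respect to a Brownian leg.

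At most $C\kappa r^2$ frozen legs meet $B_e$. By Lemma~\ref{regular}, a collision or an exit from $B_e$ has $P_0$-probability at most $C(n_0)g\kappa^3r^2+o(1)=o(1)$. We may thus replace the conditional law by $P_0$.

\medskip\noindent\emph{Creation of a condensate.}
Let $\zeta'=e^{\lambda_0-\epsilon^3/r^2}>\zeta$. We compare $P_0$ with the law $P_0'$ in which the gas in $B$ has fugacity $\zeta'$. Its loops of duration $n$ form a Poisson process of mass $n^{-1}\zeta'^{\,n}\Tr\mathsf k_B^{2n}$. There are three ranges of $n$.
\begin{itemize}
\item For $n<\epsilon'r^2$, the squared Hellinger distance between the two intensities is at most $C\sum_n(n/r^2)^2\,r^2/n^2\le C\epsilon'$.
\item For $n>r^2/\epsilon'$, both masses are at most $C\sum_nn^{-1}e^{-\epsilon^3n/r^2}$. This is small if $\epsilon'\ll\epsilon^3$.
\item In between, $P_0'$ has additional loops. Their number is Poisson with mean at most $C(\epsilon')$, and Lemma~\ref{splice} applies to each of them.
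\end{itemize}
Hence, for fixed $\epsilon$, the shadows under $P_0$ and $P_0'$ are as close as we wish if $\epsilon'$ is small and then $n_0$ is large.

\medskip\noindent\emph{Conclusion.}
Under $P_0'$, the shadow of the gas in $B$ has the law $P_{\mathsf k}$ of Lemma~\ref{ideal} and is independent of the pieces. The set $\Xi_j$ consists of $2K$ pairs of segments, so we apply that lemma $2K$ times. Choosing $\epsilon$, $\epsilon'$, $n_0$ and $g$ in this order makes the total error smaller than $\delta$.
\end{proof}

\appendix
\section{Correlation bounds}\label{s:app}

We prove Proposition~\ref{corr} by using the KMS relation at the level of kernels. An annihilation operator is moved around the trace, and it is damped whenever it passes through a region of high density. We write $\preceq$ for pointwise inequality of kernels.

\medskip\noindent\emph{Bounded annihilators.}
Divide the torus into cells of side about $g$. Let $B_x$ be the union of the cells that meet the disc of radius $D$ around $x$, where $D$ is a large constant. Let $\mathsf D_x$ be the indicator that fewer than $n_*=C(D)\kappa$ cells of $B_x$ are occupied. Put
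\[
b_x=\mathsf D_x\int_{B_x}1\{\text{the cell of }w\text{ is empty}\}\,\Psi(w)\,\dd w ,
\]
where the indicators refer to the remaining particles. In any configuration, at most $n_*$ particles can be removed by $b_x$. Schur's test gives $\|b_x\|^2\le|B_x|n_*\le C\kappa$.

A \emph{chain} is a product
\[
\cC=e^{-s_1H}b_{x_1}e^{-(s_2-s_1)H}\cdots b_{x_j}e^{-(1-s_j)H},\qquad s_i\in[\tfrac14,\tfrac12].
\]
We write $\cC[b,s]$ for $\cC$ with a further operator $b$ inserted at time $s$. In the Feynman--Kac formula, moving $\Psi(x)$ to the right through $\cC$ amounts to following one particle. Dropping its interactions replaces its path by $zp_1$. This gives an upper bound, also in the presence of the $b_{x_i}$, because their indicators increase when a particle is removed.

\medskip\noindent\emph{Damping.}
Fix the other paths, and let the followed path $\sigma$ be a bridge from $x$ to $y$ with $|x-y|\le D$. Let $I$ be the set of times $s\in[\frac14,\frac12]$ at which $\mathsf D_x=0$. For $s\in I$ choose $n_*$ particles $y_j(s)$ in distinct cells of $B_x$. The interaction energy of $\sigma$ is at least
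\[
u=ca^{-2}\int_I\sum_j1\{|\sigma(s)-y_j(s)|\le ca\}\,\dd s .
\]
We have $\E u\ge c(D)n_*|I|$. By the Markov property,
\[
\E u^2\le C(D)\,\E u\,\Big(\int_0^{g^2}\min(a^{-2},s^{-1})\,\dd s+n_*\int_{g^2}^1\frac{\dd s}s\Big)\le\frac{C(D)}g\,\E u .
\]
Use $1-e^{-u}\ge\theta u-\theta^2u^2/2$, with $\theta$ a small multiple of $g$. This gives $1-\E e^{-u}\ge c(D)gn_*|I|\ge16\mu|I|$, by \eqref{gain} and the choice of $n_*$. Thus
\[
\Psi(x)\,\cC\preceq z\int\dd y\,p_1(x-y)\Big((1-4\mu1_{|x-y|\le D})\,\cC+16\mu\int_{1/4}^{1/2}\cC[\mathsf D_x,s]\,\dd s\Big)\Psi(y).
\]

Put $\Gamma(\mathbf x;\mathbf y;\cC)=Z^{-1}\Tr(\Psi^*(\mathbf y)\Psi(\mathbf x)\cC)$, where $\mathbf x=(x,\mathbf x')$ and $\Psi(\mathbf x)=\prod_i\Psi(x_i)$. We insert the last inequality and bring $\Psi(y)$ back to its original place by cyclicity. On the way it may contract with one of the $\Psi^*(y_i)$.

In the uncontracted term containing $\mathsf D_x$, move $\Psi(y)$ to the right once more, up to time $s$, where it becomes $\Psi(w)$. If $w$ lies in an empty cell of $B_x$, the result is bounded by $C\,\cC[b_x,s]$. Otherwise $|w-x|>D$, or $w$ lies in a set of area at most $Cn_*g^2$. In these two cases we complete the second turn freely. This produces a kernel of mass $C\mu(e^{-cD^2}+n_*g^2)$, where $C$ does not depend on $D$.

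For large $D$ we obtain a symmetric kernel $\mathsf p$, with $\frac12p_1\le\mathsf p\le Cp_2$ and $\int\mathsf p\le1-\mu$, such that
\begin{align*}
\Gamma(x,\mathbf x';\mathbf y;\cC)\le{}&\int\mathsf p(x-y)\,\Gamma(y,\mathbf x';\mathbf y;\cC)\,\dd y+C\sum_ip_2(x-y_i)\,\Gamma(\mathbf x';\mathbf y\setminus y_i;\cC)\\
&+C\mu\int_{1/4}^{1/2}\Gamma(\mathbf x';\mathbf y;\cC[b_x,s])\,\dd s .
\end{align*}

\medskip\noindent\emph{Iteration.}
As $\Gamma$ is bounded, we may iterate the first term. We have $\mu\sum_n\int\mathsf p^{*n}\le1$. The usual Gaussian bound for convolution powers gives $\sum_n\mathsf p^{*n}*p_2\le CG$. So each annihilator is either contracted, with a factor $CG$, or replaced by an average of operators $Cb_x$.

When none is left, we have a chain $\cC=\cC'e^{-H/2}$ with $j$ insertions, and $j$ uncontracted points $\mathbf y_S$. H\"older's inequality for Schatten norms gives $\|\cC'\|_2\le(C\kappa)^{j/2}Z^{1/2}$. Also $\|\Psi(\mathbf y_S)e^{-H/2}\|_2^2=Z\varrho(\mathbf y_S)$, where $\varrho$ denotes the correlation function of $X$. Therefore
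\begin{equation}\label{peel}
\Gamma(\mathbf x;\mathbf y;e^{-H})\le\sum_\pi\prod_{(i,j)\in\pi}CG(x_i-y_j)\;(C\kappa)^{|S|/2}\varrho(\mathbf y_S)^{1/2},
\end{equation}
where $\pi$ runs over the partial matchings and $S$ indexes the unmatched points of $\mathbf y$.

Fix $\mathbf y$ and put $\mathsf M_j=4C(\kappa+\sum_iG(y_i-y_j))$. Let $\Theta$ be the maximum of $\varrho(\mathbf y_S)/\prod_{j\in S}\mathsf M_j$ over all subsets $S$. Applying \eqref{peel} on the diagonal gives
\[
\varrho(\mathbf y_S)\le\sqrt\Theta\prod_{j\in S}\Big(C\sum_iG(y_i-y_j)+\sqrt{C\kappa\mathsf M_j}\Big)\le\sqrt\Theta\prod_{j\in S}\mathsf M_j .
\]
Hence $\Theta\le1$, which is part (1).

For part (2), remove the paths $\sigma_j$ and drop their interactions, noting that $z^{s_j}\le e$. What remains is a configuration with open paths from the ends of the $\sigma_j$ to the points $x_j$. Bound the first leg of each open path by the free kernel. Its end either coincides with one of the $x_j$, or becomes an argument of $\Gamma$ to which \eqref{peel} applies. Under the assumption on the points, $\sup_w\sum_jG(w-x_j)\le C\kappa$, and $\varrho\le(C\kappa)^{|S|}$ on each subset $S$ of them. So each open path contributes a factor of at most $C\kappa$. \qed

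\end{document}
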